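\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Small solutions of quadratic inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a real indefinite nonsingular quadratic form of signature $(r,s)$, where $r\ge s+4$, and let $Q_+$ be a majorant of $Q$. We prove that $|Q(x)|<1$ for some nonzero integer vector $x$ with
\[
Q_+(x)\ll 1+|\det Q|^{1/s+\e}.
\]
The exponent $1/s$ is best possible. It was obtained for integral forms by Schlickewei (1985). For every signature with $r+s\ge5$ we improve the bound of Buterus, G\"otze, Hille and Margulis (2022).
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

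Let $Q$ be a real indefinite nonsingular quadratic form in $d=r+s\ge5$ variables. Write
\[
Q=\xi_1^2+\dots+\xi_r^2-\xi_{r+1}^2-\dots-\xi_d^2,\qquad Q_+=\xi_1^2+\dots+\xi_d^2
\]
with real linear forms $\xi_i$, and suppose that $r\ge s\ge1$. By the theorems of Meyer and Margulis \cite{mar}, the inequality
\begin{equation}\label{ineq}
|Q(x)|<1
\end{equation}
has a solution $x\ne0$ in $\Z^d$. We ask how large the least solution can be.

\begin{thm}\label{thm1}
Let $w=\min\left(s,\frac{d-4}2\right)$ and $\e>0$. Then \eqref{ineq} has a solution $x\ne0$ in $\Z^d$ with
\[
Q_+(x)\ll_{d,\e}1+|\det Q|^{1/w+\e}.
\]
\end{thm}

For $r\ge s+4$ the exponent is $1/s$, and it cannot be reduced. Indeed, if $N$ is a natural number and
\[
Q=x_1^2+\dots+x_r^2-N(x_{r+1}^2+\dots+x_d^2),
\]
then every nonzero solution has $Q_+(x)\ge2N=2|\det Q|^{1/s}$.

\begin{cor}
{\rm (i)} For $0<\delta<1$ there is an $x\in\Z^d$ with
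\[
|Q(x)|<\delta,\qquad 0<|x|\ll_{Q,\e}\delta^{-\frac12-\frac2w-\e}.
\]
{\rm (ii)} If $d\ge6$ and the coefficients of $Q$ are at most $H\ge1$ in modulus, then \eqref{ineq} has an integer solution with $0<|x|\ll_{d,\e}H^{(d-1)/2+\e}$.
\end{cor}

For integral forms, the bound in (ii) is due to Cassels, and an example of Kneser shows that its exponent is sharp \cite{cas}. Schlickewei \cite{sch} obtained $Q_+(x)\ll|\det Q|^{1/s}$ for integral forms with $r\ge s+3$. For real \emph{diagonal} forms with coefficients bounded away from zero, Birch and Davenport \cite{bd} reached $|\det Q|^{1+\e}$ when $d=5$. Buterus, G\"otze and Hille \cite{bgh} extended Schlickewei's bounds to such forms, with the $d$-th power of the largest coefficient in place of $\det Q$. They state the expectation that real forms in general have solutions almost as small as those of integral forms. Theorem \ref{thm1} confirms this for $r\ge s+4$, and in that range it also sharpens their diagonal result.

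For general real forms the previous bounds are those of Buterus, G\"otze, Hille and Margulis \cite[Theorem 1.3]{bghm}, which depend on the extreme eigenvalues of $Q$. In signatures $(4,1)$, $(5,1)$, $(6,2)$, $(8,4)$, for example, their exponents of $1/\delta$ in (i) are $12$, $\frac{17}2$, $\frac72$, $\frac74$, and ours are $\frac92$, $\frac52$, $\frac32$, $1$. When $r\le s+3$ we do not reach the exponents known for integral or diagonal forms.

If \eqref{ineq} has no small solution, a theta series is large at many points $t$. Following G\"otze \cite{got} and \cite{bghm}, we attach to each such $t$ an isotropic sublattice of a symplectic lattice. The plan, which goes back to \cite{bd} in the diagonal case, is to show that these rational approximations are rational multiples of one another, and to extract a large common factor by a divisor argument. Here we obtain proportionality on subspaces of small codimension by pairing the lattices attached to two different points. This is done in Section \ref{sec4}. It requires a measure estimate from Section \ref{sec2} and a consequence of Schlickewei's theorem from Section \ref{sec3}. In Section \ref{sec5} we bring in the theta series and complete the proofs.

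Our notation is as follows.
\smallskip

\noindent $\e$ is small and positive, $\eta=\e/(4d)$, and $X$ is large in terms of $d$ and $\e$.
\smallskip

\noindent $C$, and the constants implied by $\ll$, $\asymp$, depend at most on $d$ and $\e$.
\smallskip

\noindent $U\lesssim U'$ means that $U\ll_\gamma X^\gamma U'$ for every $\gamma>0$.
\smallskip

\noindent $\det M$ is the covolume of a lattice $M$ in its span $\R M$; $\det\{0\}=1$.
\smallskip

Until the end of Section \ref{sec5} we use the coordinates $\xi_i$, so that $Q(x)=x\cdot Ax$ with $A=\operatorname{diag}(\pm1,\dots,\pm1)$. We shall derive a contradiction from the existence of a lattice $\Lambda$ in $\R^d$ with $\det\Lambda\le X^{w-\e}$ and
\begin{equation}\label{hyp}
|Q(x)|\ge\log^2X\qquad(x\in\Lambda,\ 0<|x|\le X\log X).
\end{equation}

Let $1\le\lambda_1\le\dots\le\lambda_d$ be the successive minima of $\Lambda$. Choose independent vectors attaining them, and let $E_n$ be the span of the first $n$. Put $\Lambda_n=\Lambda\cap E_n$, let $\Lambda_n^*$ be its dual in $E_n$, and let $A_n$ be the symmetric operator on $E_n$ representing $Q$. Thus $A_n$ has norm at most 1. If $E_n^\pm=\{x\in E_n:Ax=\pm x\}$, then
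\begin{equation}\label{sig}
\dim E_n^\pm\ge w_n,\qquad \dim E_n^++\dim E_n^-\ge2w_n+4,
\end{equation}
where $w_n=w-d+n$.

The lattice $\Gamma_n=\Lambda_n\oplus\Lambda_n^*$ is self-dual for the form
\[
\omega(v,v')=x\cdot y'-y\cdot x'.
\]
Here and later, $v=(x,y)$ and $v'=(x',y')$. A sublattice is \emph{isotropic} if $\omega$ vanishes on it. A vector is \emph{vertical} if $x=0$. Nonzero vertical vectors of $\Gamma_n$ have $|y|\ge1/\lambda_n$.

\section{A measure estimate}\label{sec2}

The following result takes the place of the fourth moment of a quadratic Weyl sum.

\begin{thm}\label{thm2}
Let $Z,\delta\in[X^{-2},X]$. The set of $t\in[0,2]$ for which some $(x,y)\in\Gamma_n$ satisfies
\begin{equation}\label{app}
0<|x|\le Z,\qquad|y-tA_nx|\le\delta
\end{equation}
has measure $\lesssim Z\delta$.
\end{thm}

The proof combines the comparison of sublattices of different ranks used by Eskin, Margulis and Mozes \cite{emm} with bounds for polynomials on intervals, as in Kleinbock and Margulis \cite{km}.

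Let $\lambda_n\le Z_1\le X\log X$. For a sublattice $T$ of $\Gamma_n$, an interval $J$ and $\mu>0$, consider the image of $T$ under
\begin{equation}\label{map}
(x,y)\mapsto\left(x/Z_1,\ (y-tA_nx)/\mu\right).
\end{equation}
Using an orthonormal basis of $E_n$, each Pl\"ucker coordinate of this image has the form
\begin{equation}\label{poly}
\mu^{-e}p(t),\qquad p\text{ a polynomial},\quad\deg p\le e\le n.
\end{equation}
Let $F_T(J,\mu)$ be the largest modulus of these coordinates for $t\in J$. It is comparable with the supremum over $J$ of the determinant of the image.

\begin{lem}\label{lem1}
For primitive sublattices $T,T'$ of $\Gamma_n$ we have
\begin{gather}
F_{T\cap T'}(J,\mu)F_{T+T'}(J,\mu)\ll F_T(J,\mu)F_{T'}(J,\mu),\label{sub}\\
F_T([0,2],1/Z_1)\gg1.\label{low}
\end{gather}
\end{lem}

\begin{proof}
The standard inequality $\det(T\cap T')\det(T+T')\le\det T\det T'$ holds for the images at each $t$. For polynomials of bounded degree, the supremum of a product is comparable with the product of the suprema. This gives \eqref{sub}.

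For $\mu=1/Z_1$ the map \eqref{map} preserves $\omega$. So $T$ and its $\omega$-orthogonal complement $T^\perp$ in $\Gamma_n$ have images of equal determinant. Since $T+T^\perp$ has finite index in $(T\cap T^\perp)^\perp$, we get $F_{T\cap T^\perp}\ll F_T$ from \eqref{sub}. In proving \eqref{low} we may therefore take $T$ isotropic.

Let $T_0$ be the vertical part of $T$. Its image has determinant $\gg1$, as $Z_1\ge\lambda_n$. Let $T_1$, of rank $k$, be the projection of $T$ to $\Lambda_n$. Let $A'$ represent $Q$ on $\R T_1$, with eigenvalues $a_1,\dots,a_k$. By isotropy, orthogonal projection onto $\R T_1\oplus\R T_1$ annihilates $T_0$. Hence the image of $T$ has determinant at least a constant times that of
\[
\{(x/Z_1,\ Z_1(G-tA')x):x\in T_1\},
\]
where the operator $G$ on $\R T_1$ does not depend on $t$. In an orthonormal eigenbasis of $A'$, the principal minor of $G-tA'$ indexed by $I$ has $\pm\prod_{i\in I}a_i$ as its coefficient of $t^{|I|}$. Therefore
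\begin{align*}
F_T([0,2],1/Z_1)&\gg Z_1^{-k}\det T_1\prod_i\max(1,Z_1^2|a_i|)\\
&\ge\det T_1\prod_i\max(Z_1^{-2},|a_i|)^{1/2}.
\end{align*}
By \eqref{hyp}, the ellipsoid $\sum\max(Z_1^{-2},|a_i|)x_i^2<1$ contains no nonzero point of $T_1$. Minkowski's theorem now gives \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix a large integer $b$, and then $\kappa>0$ small in terms of $b$ and $d$. Put $\kappa_k=\kappa^{k(2d+1-k)}$ and $Z_1=Z/\kappa_1$. Any $x$ in \eqref{app} lies in $\Lambda_m$, where $m\le n$ is maximal with $\lambda_m\le Z_1$. On projecting $y$ to $E_m$, we may suppose that $m=n$.

Call $(J,\mu)$ \emph{bad} if $F_T(J,\mu)\le\kappa_k$ for some primitive $T$ of rank $k\ge1$, and call $T$ a witness. Badness persists as $\mu$ increases. Let $\mu(J)$ be the infimum of the bad values of $\mu$ (possibly $\infty$). By \eqref{low}, $\mu([0,2])\ge1/Z_1$.

Divide $J$ into $b$ equal parts $J'$, and suppose that $(J',\mu)$ is bad for $\nu\ge1$ of them. We claim that $(J,8nb\mu/\nu)$ is bad. Choose a witness for each of these parts. If two distinct witnesses $T,T'$ have the same rank $k$, and $T+T'$ has rank $k+i$, then \eqref{poly} and \eqref{sub} give
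\[
F_{T\cap T'}(J,\mu)F_{T+T'}(J,\mu)\le Cb^{2n}\kappa_k^2<\kappa_{k-i}\kappa_{k+i}.
\]
Since $F_{\{0\}}=\kappa_0=1$, it follows that $(J,\mu)$ is already bad. Otherwise one witness serves at least $\nu/(2n)$ parts. The claim then follows from \eqref{poly} and Remez's inequality
\[
\sup_J|p|\le(4|J|/|\mc E|)^{\deg p}\sup_{\mc E}|p|\qquad(\mc E\subset J).
\]

Thus the $\nu$-th smallest of the numbers $\mu(J')$ is at least $\nu\mu(J)/(8nb)$, and
\[
\sum_{J'}\frac{|J'|}{\mu(J')}\le C\log b\cdot\frac{|J|}{\mu(J)}.
\]
We subdivide $[0,2]$ repeatedly, until the intervals have length at most $X^{-3}$. A final interval containing a point of our set has $\mu(J)\le2\delta/\kappa_1$, with a witness of rank 1. The measure of the set is therefore
\[
\ll_b Z\delta\,(C\log b)^{3\log X/\log b}.
\]
As $b$ is arbitrary, the theorem follows.
\end{proof}

\section{Isotropic sublattices}\label{sec3}

We say that $(n,Y)$ is \emph{admissible} if $w_n\ge-\frac12$ and $\lambda_n\le Y\le X$. This implies $n\ge4$. For $0\le t\le1$ give $E_n\oplus E_n$ the norm
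\[
\|v\|=\left(|x|^2+Y^4|y-tA_nx|^2\right)^{1/2}.
\]
Let $q_1\le\dots\le q_{2n}$ be the successive minima of $\Gamma_n$ in this norm, and write
\[
D=D(n,Y,t)=q_1\cdots q_n.
\]
Nonzero vertical vectors of $\Gamma_n$ have norm at least $Y$, so $q_1\ge1$.

\begin{lem}\label{lem2}
For $u\ge\frac13$, the number of $v\in\Gamma_n$ with $\|v\|\le uY$ is $\gg Y^n/D$ and $\ll u^{2n}Y^n/D$. There is a primitive isotropic sublattice $L$ of rank $n$ with a basis whose norms are $\asymp q_1,\dots,q_n$. In particular $\det L\asymp D$.
\end{lem}

\begin{proof}
The map $(x,y)\mapsto(x/Y,Y(y-tA_nx))$ preserves $\omega$ and turns $\|v\|/Y$ into the Euclidean norm. By self-duality and Mahler's transference theorem, $q_n\ll Y\ll q_{n+1}$. The usual count of lattice points by successive minima gives the first assertion.

Since $|\omega(v,v')|\le\|v\|\|v'\|/Y^2$, the vectors of norm less than $Y$ span an isotropic subspace. Let $W$ be its intersection with $\Gamma_n$. Suppose that $W$ has rank less than $n$. Then $W^\perp/W$ has determinant 1 for the norm $\|v\|/Y$, and so contains a nonzero vector of norm $\ll Y$. This lifts to a vector of norm $\ll Y$, because $W$ has a basis of such vectors. We adjoin it and repeat until the rank is $n$.
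\end{proof}

We fix such an $L=L(t)$ for each $n,Y,t$. There are only countably many sublattices, so this can be done measurably in $t$.

The next lemma is Schlickewei's \cite{sch}. We recall the argument, since we must allow singular forms.

\begin{lem}\label{lem3}
Let $F$ be an integer-valued quadratic form on a Euclidean lattice $M$ of rank $k\le d$, with $|F(u)|\le\beta|u|^2$ on $\R M$. Let $\nu\ge0$ be the largest rank of a sublattice on which $F$ vanishes. Then some such sublattice of rank $\nu$ has determinant $\ll\beta^{(k-\nu)/2}\det M$.
\end{lem}

\begin{proof}
Let $N$ be such a sublattice of least determinant. We may suppose that $\nu<k$. Some $u\in M$ has distance $h$ from $\R N$, where
\[
0<h\ll(\det M/\det N)^{1/(k-\nu)}.
\]
On $N+\Z u$ we have $F=zl$, where $z$ is the coefficient of $u$ and $l$ is an integer-valued linear form. By the maximality of $\nu$, $l\ne0$. As $z$ has norm $1/h$, the norm of $l$ is at most $2\beta h$. The kernel of $l$ in $N+\Z u$ thus has determinant at most $2\beta h^2\det N$. By the choice of $N$ we have $2\beta h^2\ge1$, as required.
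\end{proof}

\begin{lem}\label{lem4}
Let $(n,Y)$ be admissible, $t\le1$ and $\ell=tY^2\ge1$. Let $W\subset\Gamma_n$ be isotropic of rank $n-m$, and let the natural number $R$ divide $x\cdot y$ for every $(x,y)\in W$. Then
\[
\det W\gg\ell^{(w_n-m)/2}S^{(n-w_n)/2},\qquad\text{where }S=\min(R/t,\ell).
\]
\end{lem}

\begin{proof}
Let $W_0$, of rank $h$, be the vertical part of $W$. Then $\det W_0\gg Y^h\ge\ell^{h/2}$. Give $M=W/W_0$ the quotient norm; its rank is $k=n-m-h$. On $\R W$ we have
\[
x\cdot y'=t\,x\cdot A_nx'+\phi(v,v'),\qquad|\phi(v,v')|\le|x|\,\|v'\|/Y^2.
\]
All three forms are symmetric, and so they descend to $\R M$. Take orthonormal coordinates $z_i$ on $\R M$ with $|x|^2=\sum\sigma_i^2z_i^2$, where $0<\sigma_i\le1$. By symmetry, the matrix of $\phi$ satisfies
\begin{equation}\label{phi}
|\phi_{ij}|\le\min(\sigma_i,\sigma_j)/Y^2.
\end{equation}

We apply Lemma \ref{lem3} to $F=x\cdot y/R$, using the new norm $\|z\|_*^2=\sum\sigma_iz_i^2$. We have $|x|\le\|z\|_*$ and $\phi(z,z)\ll\|z\|_*^2/Y^2$, so we may take $\beta\ll t/R$. A nonzero zero of $F$ in $M$ has $x\ne0$ and $Q(x)\ll\|z\|_*^2/\ell$. By \eqref{hyp} it satisfies $\|z\|_*\gg\ell^{1/2}$. Hence
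\[
\det M\prod_i\sigma_i^{1/2}\gg\ell^{\nu/2}(R/t)^{(k-\nu)/2}.
\]
If $g$ of the $\sigma_i$ are less than $2d/\ell$, it follows that
\begin{equation}\label{detW}
\det W\gg S^{(n-m)/2}(\ell/S)^{(h+g+\nu)/2}.
\end{equation}

On the span of the other $k-g$ coordinate vectors, \eqref{phi} gives $|\phi(z,z)|\le t|x|^2/2$. This span is mapped by $x$ bijectively onto a subspace of $E_n$ of codimension $j=m+h+g$. By \eqref{sig}, the positive and negative indices of $F$ are each at least $w_n-j$, and their sum is at least $2(w_n-j)+4$. By Meyer's theorem, we can split rational hyperbolic planes from the nonsingular part of $F$ until what is left is definite or has dimension at most 4. Thus $\nu\ge w_n-j$, that is, $h+g+\nu\ge w_n-m$. We insert this in \eqref{detW}.
\end{proof}

\section{Rational ratios and common factors}\label{sec4}

Let $B$ be a large constant depending on $d$. We call $t$ \emph{regular} for $(n,Y)$ if $tY^2\ge B^2$ and
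\begin{equation}\label{reg}
\|v\|\le B|x|
\end{equation}
holds on a subspace of $\R L(t)$ of codimension at most $(w_n+4)/2$. In this section we bound the number of regular points at which $D$ is small.

\begin{thm}\label{thm3}
Let $(n,Y)$ be admissible and $0<\tau\le1$. Let $t_1,\dots,t_K\in[\tau/2,\tau]$ be at least $Y^{-2}$ apart. Suppose that, for each $k\le n$, the values of $q_k$ at these points differ by a factor of at most $2$. Suppose also that $w_n\le0$, or that every $t_j$ is regular. Then
\[
K^2Y^{w_n}\le X^{\e/2}D(n,Y,t_1).
\]
\end{thm}

We write $q_k$ and $D$ for the values at $t_1$, and put $q=q_1$. The lattice $L_j=L(t_j)$ always carries the norm belonging to $t_j$. Observe first that
\begin{equation}\label{K}
K\lesssim q^2.
\end{equation}
This is trivial if $q\ge Y/2$. Otherwise a shortest vector at $t_j$ is not vertical, and it satisfies \eqref{app} on $[t_j,t_j+Y^{-2}]$ with $Z=2q$, $\delta=4q/Y^2$. So \eqref{K} follows from Theorem \ref{thm2}.

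Since $D\ge q^4$, this settles the case $w_n\le0$. For the rest of the section we suppose that $w_n>0$ and, for a contradiction, that
\begin{equation}\label{con}
D<X^{-\e/2}K^2Y^{w_n}.
\end{equation}
As $D\ge q^n$ and $n\ge2w_n+4$, we deduce from \eqref{K} that $q^2=o(Y)$.

\begin{lem}\label{lem5}
An integer-valued bilinear form on $L_i\times L_j$ of norm $\ll q^2/Y^2$ has rank less than $w_n$.
\end{lem}

\begin{proof}
Let the rank be $m$. A nonzero $m\times m$ minor in the bases of Lemma \ref{lem2} gives
\[
1\ll(q/Y)^m\,q_{n-m+1}\cdots q_n\le(q^2/Y)^mDq^{-n}.
\]
If $m\ge w_n$, then $D\gg q^{n-2w_n}Y^{w_n}\gtrsim K^2Y^{w_n}$, contrary to \eqref{con}.
\end{proof}

We say that a pair $(i,j)$ is \emph{$H$-linked} if there are coprime natural numbers $a,c$ with
\begin{equation}\label{link}
a,c\le H,\qquad|ct_j-at_i|\le H/Y^2.
\end{equation}
This relation is symmetric, and $i=j$ is allowed. A set $\mc S$ of indices is $H$-linked if $\gg|\mc S|^2$ of its pairs are.

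\begin{lem}\label{lem6}
We have
\begin{equation}\label{size}
1/\tau\ll q^2\ll\tau Y^2,
\end{equation}
and $\{1,\dots,K\}$ is $Cq^2$-linked.
\end{lem}

\begin{proof}
The symmetric form $x\cdot y'$ on $L_j$ is integer-valued and has norm $\ll\tau$. If $v\ne0$ satisfies \eqref{reg} and $x\in E_n^\pm$, then
\[
\pm x\cdot y\ge(t_j-B/Y^2)|x|^2>0.
\]
By \eqref{sig} and regularity, the rank of the form is at least $2w_n+4-(w_n+4)=w_n$. Lemma \ref{lem5} therefore forces $q^2=o(\tau Y^2)$.

Let $(x_j,y_j)$ be a shortest vector of $L_j$. It is not vertical, as $q=o(Y)$. We have
\begin{equation}\label{pair}
x_i\cdot y_j=t_j\,x_i\cdot A_nx_j+O(q^2/Y^2)\ll\tau q^2.
\end{equation}
If $x_j\cdot y_j=0$, then $Q(x_j)=o(1)$, contrary to \eqref{hyp}. So $x_j\cdot y_j$ is a nonzero integer, and \eqref{size} follows.

The matrix $(x_i\cdot y_j)$ has rank at most $n$ and no zero on its diagonal. Any $n+1$ indices therefore include two distinct ones with $x_i\cdot y_j\ne0$. By averaging (or by taking $i=j$ when $K\le n$), we have
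\[
(a,c):=(x_i\cdot y_j,\ x_j\cdot y_i)\ne(0,0)
\]
for $\gg K^2$ pairs. By \eqref{pair}, $ct_j-at_i\ll\tau q^2/Y^2=o(\tau)$. Hence $a$ and $c$ are nonzero and of the same sign. On removing their common factor we obtain \eqref{link} with $H=Cq^2$.
\end{proof}

\begin{lem}\label{lem7}
Let $\mc S$ be $H$-linked, where $|\mc S|\gtrsim K$ and $H\ll q^2$. There is a natural number $R\gtrsim K$ for which the following hold.
\begin{enumerate}
\item[(i)] Some $L_j$ has a sublattice $W$ of rank $n-m$, with $m<w_n$, such that
\[
\det W\ll D(H/Y^2)^{m/2}
\]
and $R$ divides $x\cdot y$ for all $(x,y)\in W$.
\item[(ii)] Some $\mc S'\subset\mc S$ with $|\mc S'|\gtrsim K$ is $CR$-linked.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(i,j)$ satisfy \eqref{link}, and put $\rho=a/c$. The form
\[
\beta(v,v')=c\,x\cdot y'-a\,y\cdot x'\qquad(v\in L_i,\ v'\in L_j)
\]
is integer-valued and has norm $\ll H/Y^2$. By Lemma \ref{lem5} its rank $m$ is less than $w_n$. Let $W_i\subset L_i$ and $W_j\subset L_j$ be its kernels. The induced pairing of $L_i/W_i$ with $L_j/W_j$ has a nonzero integer determinant, whence
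\begin{equation}\label{ker}
\det W_i\det W_j\ll D^2(H/Y^2)^m.
\end{equation}
Both $\R L_i$ and $\R L_j$ are their own $\omega$-orthogonal complements. Consequently
\begin{equation}\label{int}
\begin{split}
\R W_i&=\{(x,y)\in\R L_i:(x,\rho y)\in\R L_j\},\\
\R W_j&=\{(x,\rho y):(x,y)\in\R W_i\}.
\end{split}
\end{equation}

We now improve the approximation \eqref{link}. Require of $(x,y)\in\R W_i$ that $(x,y)$ and $(x,\rho y)$ lie in the subspaces supplied by the regularity of $t_i$ and $t_j$, and that $x\in E_n^++E_n^-$. The number of linear conditions is at most
\[
(w_n+4)+(n-2w_n-4)<n-m.
\]
So there is a nonzero solution. It has $|A_nx|=|x|\ne0$ and
\[
|t_j-\rho t_i|\,|x|\le|\rho y-t_jA_nx|+\rho|y-t_iA_nx|\le(1+\rho)B|x|/Y^2.
\]
Since $t_iY^2\ge B^2$, this gives $\rho\ll1$, and then
\begin{equation}\label{good}
t_j-\rho t_i\ll Y^{-2}.
\end{equation}

Interchanging $i$ and $j$ interchanges the two kernels. We can thus fix $i$ so that, for $\gg|\mc S|$ indices $j\in\mc S$, the pair $(i,j)$ is $H$-linked and $\det W_j\le\det W_i$. By \eqref{ker}, these $W_j$ satisfy the determinant bound in (i). Write $\rho_j$ for the corresponding ratio. By \eqref{good}, each ratio belongs to $O(1)$ indices $j$.

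Let $N_1$ be the index of the $x$-projection of $L_i$ in the primitive sublattice of $\Lambda_n$ with the same span. Define $N_2$ in the same way for the $y$-projection. Relative to a reduced basis of $\Lambda_n$ and its dual basis, $L_i$ has a basis with integer coordinates $\ll X^C$. Hence $N=N_1N_2\ll X^C$.

Let $(x,y)\in\R L_i$. If $x\in\Lambda_n$, then $(N_1x,y')\in L_i$ for some $y'$, and isotropy gives $N_1x\cdot y=x\cdot y'\in\Z$. Likewise $N_2x\cdot y\in\Z$ if $y\in\Lambda_n^*$. Now let $(x,\rho_jy)\in W_j$, and let $k$ be the integer $x\cdot\rho_jy$. By \eqref{int}, we may apply these two remarks to $(x,y)$ and $(\rho_jx,\rho_jy)$. We find that $Nk/\rho_j$ and $Nk\rho_j$ are integers. So if $\rho_j=a/c$ in lowest terms, then
\[
a_jc_j\mid k,\qquad\text{where }a_j=\frac a{\gcd(a,N)},\quad c_j=\frac c{\gcd(c,N)}.
\]

By the divisor bound and a dyadic division, there is a set $\mc S'$ of $\gtrsim K$ of our indices on which both greatest common divisors are fixed, while $a_j$ and $c_j$ each vary by a factor of at most 2. Take $R=a_jc_j$ and $W=W_j$ for one $j\in\mc S'$. There are $O(R)$ possible ratios $\rho_j$ on $\mc S'$, so $R\gtrsim K$. This proves (i).

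Finally, \eqref{good} gives $t_j=\alpha a_j/c_j+O(Y^{-2})$ on $\mc S'$, with $\alpha$ independent of $j$. Therefore
\[
c_ja_lt_j-a_jc_lt_l\ll R/Y^2\qquad(j,l\in\mc S'),
\]
which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Lemma \ref{lem7} to the set in Lemma \ref{lem6}. If $R<HX^{-\eta}$, apply it again with $\mc S'$, $CR$ in place of $\mc S$, $H$. Since $1\le H\ll X$, after $O(1/\eta)$ steps we reach a stage at which $R\ge HX^{-\eta}$.

We use Lemma \ref{lem4} for the lattice $W$ found at this stage, with $t=t_j$. By \eqref{K} and \eqref{size}, the number $S=\min(R/t,tY^2)$ satisfies
\[
S\gg HX^{-\eta},\qquad S\gg1/t,\qquad S\gtrsim K.
\]
Since $n-w_n\ge m+(w_n-m)+4$, we obtain
\[
D(H/Y^2)^{m/2}\gtrsim(tY^2)^{(w_n-m)/2}(HX^{-\eta})^{m/2}\,t^{-(w_n-m)/2}K^2.
\]
That is, $D\gtrsim X^{-m\eta/2}K^2Y^{w_n}$. As $m\eta/2\le\e/8$, this contradicts \eqref{con}.
\end{proof}

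\section{The theta series and the choice of scale}\label{sec5}

Let $p$ be the number of $\lambda_i$ not exceeding $X^{1-\eta}$, and let $V=\det\Lambda_p$. Then
\[
1\ll V\ll X^{w-\e-(d-p)(1-\eta)}\le X^{w_p-3\e/4}.
\]
Hence $w_p\ge\frac12$, the pair $(p,X)$ is admissible, and
\begin{equation}\label{M}
\mc M:=(X^{w_p}/V)^{1/2}\gg X^{3\e/8}.
\end{equation}
For admissible $(n,Y)$, define
\[
\psi(n,Y,t)=Y^{2+w_n/2}D(n,Y,t)^{-1/2}.
\]
Put $t_0=X^{-2+\eta/2}$.

\begin{lem}\label{lem8}
We have
\[
\int_{t_0}^1\psi(p,X,t)\,dt\gg\mc M.
\]
\end{lem}

\begin{proof}
Let
\[
\theta(t)=\sum_{x\in\Lambda_p}\exp\left(-\pi|x|^2/X^2+\pi itQ(x)\right),
\]
and let $\theta_0(t)$ be $V^{-1}$ times the corresponding integral over $E_p$. Write $\mc L=\log X$. By \eqref{hyp},
\[
\mc L\int_\R e^{-\pi\mc L^2t^2}\theta(t)\,dt=\sum_{x\in\Lambda_p}\exp\left(-\frac{\pi|x|^2}{X^2}-\frac{\pi Q(x)^2}{4\mc L^2}\right)\ll1.
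\]
Both $E_p^+$ and $E_p^-$ are nonzero, so the set of $x\in E_p$ with $|x|\le X$ and $|Q(x)|\le\mc L$ has volume $\gg\mc LX^{p-2}$. Consequently
\[
\int_\R e^{-\pi\mc L^2t^2}\theta_0(t)\,dt\gg X^{p-2}/V\gg X.
\]

By \eqref{sig}, $\theta_0(t)\ll X^pV^{-1}(1+X^2|t|)^{-5/2}$, so the range $|t|>t_0$ contributes $o(X^{p-2}/V)$ to the last integral. For $|t|\le t_0$, Poisson summation gives
\[
|\theta(t)-\theta_0(t)|\le|\theta_0(t)|\sum_{0\ne y\in\Lambda_p^*}\exp\left(-X^{2-\eta}|y|^2\right)\ll1,
\]
because $\Lambda_p^*$ has minimum at least $X^{\eta-1}$. The range $|t|>1$ is negligible. Since $|\theta|$ is even, we conclude that
\begin{equation}\label{big}
\int_{t_0}^1|\theta(t)|\,dt\gg X^{p-2}/V.
\end{equation}

As in \cite{got} and \cite{bghm}, differencing followed by Poisson summation yields
\begin{align*}
|\theta(t)|^2&\le\sum_{x\in\Lambda_p}e^{-\pi|x|^2/(2X^2)}\bigg|\sum_{u\in\Lambda_p}e^{-2\pi|u+x/2|^2/X^2+2\pi it\,u\cdot A_px}\bigg|\\
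&\ll\frac{X^p}V\sum_{v\in\Gamma_p}e^{-\pi\|v\|^2/(2X^2)}\ll\frac{X^{2p}}{V\,D(p,X,t)}.
\end{align*}
Here the norm is taken with $Y=X$, and the last step uses Lemma \ref{lem2}. We insert this in \eqref{big}.
\end{proof}

The points $t$ in Lemma \ref{lem8} need not be regular. We remedy this by decreasing $n$ and $Y$.

\begin{lem}\label{lem9}
For each $t\in[t_0,1]$ there is an admissible pair $(n,Y)$, taken from a fixed set of $O(\log X)$ pairs, such that $\psi(n,Y,t)\gg\psi(p,X,t)$ and one of the following holds:
\begin{enumerate}
\item[(a)] $w_n\le0$, or $t$ is regular for $(n,Y)$;
\item[(b)] $w_n\ge\frac12$ and $tY^2<B^2$.
\end{enumerate}
Moreover $n\le p$.
\end{lem}

\begin{proof}
We start from $(p,X)$. As long as neither (a) nor (b) holds, we make one of two moves.

Suppose that $Y>B^{1/2}\lambda_n$. We replace $Y$ by $YB^{-1/2}$. Since $t$ is not regular, the map $v\mapsto x$ on $\R L(t)$ has $f>(w_n+4)/2$ singular values less than $1/B$. The square of the new norm is $|x|^2+B^{-2}(\|v\|^2-|x|^2)$, so the determinant of this lattice is multiplied by at most $(\sqrt2/B)^f$. Now $D$ is at most a constant times the determinant of any sublattice of rank $n$. Hence $\psi$ is multiplied by a factor
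\[
\gg B^{f/2-1-w_n/4}\ge B^{1/8},
\]
with an implied constant depending only on $d$. As $B$ is large, $\psi$ does not decrease.

Suppose that $Y\le B^{1/2}\lambda_n$. We first replace $Y$ by $\lambda_n$, which changes $\psi$ by a bounded factor. We then replace $n$ by $n-1$. A point of $\Gamma_n$ of norm at most $Y/3$ has $x\in\Lambda_{n-1}$. Projecting $y$ to $E_{n-1}$ gives a point of $\Gamma_{n-1}$ of norm at most $Y/3$. This map is injective, since nonzero vertical vectors have norm at least $Y$. By Lemma \ref{lem2},
\[
D(n-1,Y,t)\ll D(n,Y,t)/Y,
\]
that is, $\psi(n-1,Y,t)\gg\psi(n,Y,t)$.

Both moves preserve admissibility, so the process stops. The second move occurs at most $d$ times. The final $Y$ is one of $X,\lambda_1,\dots,\lambda_p$ divided by a power of $B^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In case (b) of Lemma \ref{lem9}, the norm at $t$ is comparable with the norm at $0$. So
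\[
D(n,Y,t)\asymp\lambda_1\cdots\lambda_n\gg VX^{n-p},
\]
and
\[
\psi(n,Y,t)\ll(Y/X)^{2+w_n/2}X^2\mc M\ll(tX^2)^{-9/8}X^2\mc M.
\]
These $t$ contribute $o(\mc M)$ to the integral in Lemma \ref{lem8}.

We divide the remaining $t$ according to the pair $(n,Y)$ and the dyadic ranges of $t,q_1,\dots,q_n$. There are $\lesssim1$ classes. One of them, of measure $\mu$ say, has
\[
\mu\,Y^{2+w_n/2}D^{-1/2}\gtrsim\mc M.
\]
This class contains $K\gg\mu Y^2$ points that are at least $Y^{-2}$ apart. By \eqref{M},
\[
K^2Y^{w_n}\gtrsim X^{3\e/4}D,
\]
contrary to Theorem \ref{thm3}. Thus \eqref{hyp} fails for every lattice of determinant at most $X^{w-\e}$, once $X$ is large.

We return to the original coordinates and take
\[
\Lambda=\{(\log X)(\xi_1(x),\dots,\xi_d(x)):x\in\Z^d\}.
\]
Its determinant is $(\log X)^d|\det Q|^{1/2}$. This is at most $X^{w-\e}$ for some sufficiently large
\[
X\ll1+|\det Q|^{1/(2w-4\e)}.
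\]
The failure of \eqref{hyp} gives a solution $x\ne0$ of \eqref{ineq} with $Q_+(x)\le X^2$. Since $\e$ is arbitrarily small, the theorem is proved.
\end{proof}

\begin{proof}[Proof of the Corollary]
(i) If $r>s+4$, we restrict $Q$ to a rational subspace on which it has signature $(s+4,s)$. So we may suppose that $d=2w+4$. Theorem \ref{thm1}, applied to $Q/\delta$, then gives $|x|^2/\delta\ll_{Q,\e}\delta^{-d/w-\e}$.

(ii) Here $w\ge1$. We obtain $Q_+$ from an orthogonal diagonalization of $Q$. Let $\mu$ be the least modulus of an eigenvalue. If $\mu H^{d-1}$ is smaller than a suitable constant, we apply Minkowski's theorem to an ellipsoid with one semiaxis $CH^{(d-1)/2}$, along the corresponding eigenvector, and all others $(dH)^{-1/2}$. Inside it we have $|Q|<1$. Otherwise $1+|\det Q|\ll\mu H^{d-1}$, and Theorem \ref{thm1} gives a solution with
\[
\mu|x|^2\le Q_+(x)\ll(\mu H^{d-1})^{1+\e/d}\ll\mu H^{d-1+\e}.\qedhere
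\]
\end{proof}

\end{document}
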